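\documentclass{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\Ed{\mathsf{E}}
\newcommand\Conf{\mathsf{Q}}
\newcommand\rate{\mathsf{c}}
\newcommand\Q{\mathcal{Q}}
\newcommand\G{\mathsf{G}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}

\begin{document}

\title[The conductor--insulator transition of the lattice Coulomb gas]
{The two-dimensional lattice Coulomb gas is an insulator exactly in the Kosterlitz--Thouless phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kosterlitz--Thouless transition of the two-dimensional lattice Coulomb gas (the Villain gas) is a conductor--insulator transition. The charges move by reversible nearest-neighbor jumps on a torus of side $L$, and the conductivity is the diffusion constant of the total current per unit volume. At every temperature above the critical one, the conductivity is bounded away from zero uniformly in $L$. At and below the critical temperature, it tends to zero, and the current is sub-diffusive in the thermodynamic limit. The conductivity also tends to zero as the temperature decreases to its critical value. This behavior was predicted in the 1970s, and it does not occur for exclusion processes with finite-range interactions and non-degenerate rates. The proofs use no small parameter.
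\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:1}

We study integer charges on a square lattice that interact through the two-dimensional Coulomb potential and move by nearest-neighbor jumps. Let $\T=(\Z/L\Z)^2$ with $L\ge3$, and let $\Ed$ be its set of edges, oriented in the positive coordinate directions. An element of $\R^{\Ed}$ is called a one-form. For a function $\theta$ on $\T$ and $e=(x,y)$, we set $(d\theta)_e=\theta_y-\theta_x$. For a one-form $m$, we denote by $dm$ the function on the faces given by the counterclockwise circulation of $m$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Euclidean inner product and norm, and $d^*$ for the adjoint of $d$. On the faces, $dd^*=-\Delta$ is the lattice Laplacian.

The charges sit on the faces. Let $\Conf$ be the set of integer-valued functions $q$ on the faces with total sum zero. The lattice Coulomb gas at inverse temperature $\beta>0$ is the probability measure on $\Conf$ given by
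\begin{align}\label{:1a}
\nu(q)\propto e^{-\beta H(q)},\qquad H(q)=2\pi^2\langle q,(-\Delta)^{-1}q\rangle .
\end{align}
This model is also called the Villain gas \cite{FS,GS}.

Let $\delta_e$ be the indicator of an edge $e$. The jump $q\mapsto q\pm d\delta_e$ carries a unit charge across $e$. It may displace a charge, create a neutral pair, or annihilate one. Let $\{q_t\}$ be the stationary Markov chain with $q_0\sim\nu$ and generator
\begin{align*}
\mathcal{L}f(q)=\sum_{e\in\Ed}\sum_{\pm}\rate(q,q\pm d\delta_e)\{f(q\pm d\delta_e)-f(q)\}.
\end{align*}
Throughout the paper, the rates satisfy two conditions for all $q'=q\pm d\delta_e$.

\smallskip\noindent
(\textbf{A1}) $\nu(q)\rate(q,q')=\nu(q')\rate(q',q)$.

\smallskip\noindent
(\textbf{A2}) There exists a constant $c_0\ge1$, independent of $L$ and $\beta$, such that
\begin{align*}
c_0^{-1}\min\{\nu(q),\nu(q')\}\le\nu(q)\rate(q,q')\le c_0\min\{\nu(q),\nu(q')\}.
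\end{align*}

\noindent
The Metropolis rates correspond to $c_0=1$.

Let $a$ be the one-form equal to $1$ on the horizontal edges and to $0$ on the vertical edges. The total current $J_t$ starts at zero and changes by $\pm a_e$ at each jump $q\mapsto q\pm d\delta_e$. It is thus the net upward displacement of charge up to time $t$. We set
\begin{align}\label{:1b}
\sigma_L(t)=\frac{\mathbf{E}[J_t^2]}{2tL^2},\qquad \sigma_L=\lim_{t\to\infty}\sigma_L(t).
\end{align}
The limit exists because $\sigma_L(t)$ is non-increasing in $t$ (Lemma \ref{l:21}). Up to the factor $\beta$, the constant $\sigma_L$ is the Green--Kubo conductivity. If the charges are the vortices of a superconducting film, then it is the linear resistance of the film.

The basic question is whether $\sigma_L$ remains positive as $L\to\infty$. For reversible exclusion processes with finite-range interactions and non-degenerate rates, the conductivity does not degenerate, even near a critical point \cite{Sp,SY}. A different behavior was predicted for the Coulomb gas. Kosterlitz and Thouless \cite{KT} argued that the charges are bound in neutral pairs at low temperature, and that the gas begins to conduct when the pairs unbind. The dynamical theory of Ambegaokar, Halperin, Nelson, and Siggia \cite{AHNS,HN} predicts that the conductivity is zero at and below the critical temperature. Above that temperature, it should be of the order of the inverse square of the correlation length. Simulations of essentially the dynamics above support this prediction \cite{LT,WW,WWJ}.

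The equilibrium transition is well established. It is usually described in terms of the Villain model, whose vortices form the gas \eqref{:1a}. On a finite graph $G$, this model is the law of angles $\theta_x\in(-\pi,\pi]$ with density proportional to
\begin{align}\label{:1c}
\prod_{\{x,y\}\text{ edge of }G}w(\theta_x-\theta_y),\qquad w(t)=\sum_{j\in\Z}e^{-\beta(t+2\pi j)^2/2}.
\end{align}
Let $\tau_G(x,y)$ be the expectation of $\cos(\theta_x-\theta_y)$. We write $|z|$ for the maximum norm on $\Z^2$, and set $B_r=\{|z|\le r\}$ and $\partial B_r=\{|z|=r\}$. Let $\tau_{\Z^2}$ be the increasing limit of $\tau_{B_r}$. The critical point is
\begin{align*}
\beta_c=\sup\{\beta>0\,;\ \tau_{\Z^2}(0,z)\text{ decays exponentially in }|z|\}.
\end{align*}
The interval $[\beta_c,\infty)$ is the Kosterlitz--Thouless phase, and $(0,\beta_c)$ is the plasma phase. It is classical that $\beta_c>0$. Fr\"ohlich and Spencer \cite{FS} proved $\beta_c<\infty$; see \cite{AHPS} for another proof. Lammers \cite{La} identified $\beta_c$ with the delocalization threshold of the dual discrete Gaussian model. Debye screening was proved by Brydges \cite{Bry} in a perturbative regime, and by D'Alimonte and Lammers \cite{DL} for all $\beta<\beta_c$.

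These results concern the equilibrium measure. To our knowledge, it has not been proved at any temperature that the conductivity vanishes. We prove that it vanishes precisely in the Kosterlitz--Thouless phase.

\begin{theorem}\label{t:1}
Assume \textup{(\textbf{A1})} and \textup{(\textbf{A2})}.
\\\thetag{1} Let $0<\beta<\beta_c$. Then there exists $c>0$ such that
\begin{align*}
\sigma_L(t)\ge\sigma_L\ge c\quad\text{ for all }L\ge3\text{ and }t>0.
\end{align*}
\thetag{2} Let $\beta\ge\beta_c$. Then
\begin{align*}
\lim_{L\to\infty}\sigma_L=0,\qquad\lim_{\min\{L,t\}\to\infty}\sigma_L(t)=0 .
\end{align*}
\end{theorem}

In particular, the dichotomy does not depend on the order in which $L$ and $t$ tend to infinity.

We deduce Theorem \ref{t:1}\thetag{2} from a bound that is valid on both sides of $\beta_c$. Let
\begin{align}\label{:1d}
\Phi_\beta(r)=\sum_{y\in\partial B_r}\tau_{B_r}(0,y),\qquad
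\xi(\beta)=\inf\{r\in\mathbb{N}\,;\ \Phi_\beta(r)<1/2\}.
\end{align}
The number $\xi(\beta)$ is a finite-volume correlation length. It is infinite for $\beta\ge\beta_c$ and diverges as $\beta\uparrow\beta_c$ (Lemma \ref{l:33}).

\begin{theorem}\label{t:2}
Assume \textup{(\textbf{A1})} and \textup{(\textbf{A2})}. For each compact set $I\subset(0,\infty)$, there exists a constant $C$ such that, for all $\beta\in I$, $L\ge3$, and $t\ge1$,
\begin{align}\label{:1e}
\sigma_L(t)\le\frac{C}{\log\big(2+\min\{L,\xi(\beta),\log t\}\big)} .
\end{align}
In particular, the conductivity vanishes continuously at the critical point:
\begin{align}\label{:1f}
\lim_{\beta\uparrow\beta_c}\limsup_{L\to\infty}\sigma_L=0 .
\end{align}
\end{theorem}

\begin{remark}
\thetag{1} By Theorem \ref{t:1} and \cite{La}, the gas conducts if and only if the dual discrete Gaussian model is localized.
\\\thetag{2} The bound \eqref{:1e} is not expected to be sharp. The predicted power laws in $L$ and $\xi$ \cite{HN,WW} are not proved here. We also do not treat gases with an additional core energy, because we use correlation inequalities for \eqref{:1c}.
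\end{remark}

We now outline the proofs. Both start from the variational formula
\begin{align}\label{:1g}
L^2\sigma_L=\inf_F\Q(F),\qquad
\Q(F)=\sum_{q\in\Conf}\sum_{e\in\Ed}\nu(q)\rate(q,q+d\delta_e)\{a_e-\nabla_eF(q)\}^2 .
\end{align}
Here $\nabla_eF(q)=F(q+d\delta_e)-F(q)$, and $F$ runs over the bounded functions on $\Conf$. The gas is thus an insulator if and only if the current is approximately the increment of a function of the charges. Such a function plays the role of a total polarization. The dipole moment is defined only modulo $L$, and one might try to lift it by matching the charges into neutral pairs. No expansion that would control such a matching is available near $\beta_c$.

Instead, we take the conditional expectation, given the charges, of a spin observable that measures the twist of the angles at scale $R$:
\begin{align}\label{:1h}
\sum_{x}\sum_{R/2<|z|\le R}z_1\sin(\theta_{x+z}-\theta_x).
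\end{align}
Each term changes little under one jump, but the dipole field of the jump twists all the terms coherently. After normalization, the response has mean $a_e$ and fluctuations of order one. We show that the responses at different scales are almost uncorrelated. Averaging over about $\log L$ scales then removes the fluctuations. The only information on the phase that we need is $\Phi_\beta(r)\ge1/2$.

In the plasma phase, a function $F$ with small $\Q(F)$ would turn the winding number of the spins around the torus into an almost conserved quantity. We exclude this by reflecting clusters of spins. A cluster has $n$ sites with probability at most $Ce^{-cn}$. In two dimensions, it can be reflected one site at a time at a cost of only $e^{C\sqrt n\log(n+1)}$. The first factor dominates the second however small $c$ is, so that the argument reaches every $\beta<\beta_c$.

Several ingredients come from earlier work. Formula \eqref{:1g} belongs to the theory of \cite{KV,DFGW,Sp}. The use of a conditional expectation of a shift-covariant quantity as a trial function appears in Osada's study of self-diffusion for the Ginibre interacting Brownian motion \cite{Os}. No result of that paper is needed here. The decomposition into spin waves and charges is from \cite{JKKN,GS}, and the duality argument in Lemma \ref{l:46} is a variant of the covariance identity in \cite{EL}. The reflection clusters are those of Wolff \cite{Wo}; see also \cite{Ch,DF}. Exponential volume bounds for related clusters were obtained in \cite{DL}. Canonical paths are bounded by the cut-width in \cite{BKMP}, and the comparison of a surface cost with a volume probability is familiar from dilute magnets \cite{CMM}.

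We proceed in the following order. In Section \ref{s:2}, we prove \eqref{:1g}. In Section \ref{s:3}, we couple the gas to the Villain model. In Section \ref{s:4}, we construct the trial functions. In Section \ref{s:5}, we prove a covariance inequality in the plasma phase. In Section \ref{s:6}, we derive Theorems \ref{t:1} and \ref{t:2}. Section \ref{s:7} collects the standard facts that we use.

The letters $c$ and $C$ denote positive constants that depend only on $\beta$ and $c_0$ and may change from line to line. In Lemma \ref{l:31}, in \eqref{:3f}, and in Section \ref{s:4}, they are uniform for $\beta$ in compact subsets of $(0,\infty)$.

\section{Variational formula for the conductivity}\label{s:2}

In this section, we reduce the main theorems to estimates of $\Q$. By (\textbf{A2}), the rates are at most $c_0$, so that $\mathcal{L}$ is a bounded self-adjoint operator on $L^2(\nu)$.

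\begin{lemma}\label{l:21}
The function $\sigma_L(t)$ is non-increasing and bounded by $c_0$, and \eqref{:1g} holds. Moreover, for each bounded $F$,
\begin{align}\label{:2a}
L^2\sigma_L(t)\le2\Q(F)+\frac4t\|F\|_{L^2(\nu)}^2 .
\end{align}
\end{lemma}
\begin{proof}
Let $J_t^F=J_t-F(q_t)+F(q_0)$. Let $V(q)$ be its drift, that is, the sum of its possible jumps from $q$ weighted by their rates. Then $J^F_t-\int_0^tV(q_u)du$ is a martingale, and its variance is $2t\Q(F)$ by (\textbf{A1}). Time reversal on $[0,t]$ preserves the law of the chain. It changes the sign of $J_t^F$ and fixes $\int_0^tV(q_u)du$. These two random variables are therefore orthogonal, and
\begin{align}\label{:2b}
\mathbf{E}[(J_t^F)^2]=2t\Q(F)-\mathbf{E}\Big[\Big(\int_0^tV(q_u)du\Big)^2\Big].
\end{align}
Hence $\mathbf{E}[J_t^2]\le4t\Q(F)+8\|F\|^2_{L^2(\nu)}$, which is \eqref{:2a}.

Now let $V$ be the drift for $F=0$. From \eqref{:2b},
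\begin{align*}
L^2\sigma_L(t)=\Q(0)-\int_0^t\Big(1-\frac ut\Big)(V,e^{u\mathcal{L}}V)_{L^2(\nu)}\,du .
\end{align*}
The integrand is non-negative and $\Q(0)\le c_0L^2$, which gives the first two claims. By the spectral theorem, the integral increases to
\begin{align*}
\sup_F\big\{2(V,F)_{L^2(\nu)}-(F,-\mathcal{L}F)_{L^2(\nu)}\big\},
\end{align*}
and it is enough to take bounded $F$. From (\textbf{A1}), we have
\begin{align*}
(V,F)_{L^2(\nu)}&=-\sum_{q,e}\nu(q)\rate(q,q+d\delta_e)\,a_e\nabla_eF(q),\\
(F,-\mathcal{L}F)_{L^2(\nu)}&=\sum_{q,e}\nu(q)\rate(q,q+d\delta_e)\,(\nabla_eF(q))^2 .
\end{align*}
The expression under the supremum is thus $\Q(0)-\Q(-F)$. This proves \eqref{:1g}.
\end{proof}

\section{The Villain model associated with the Coulomb gas}\label{s:3}

In this section, we realize the charges as the vortices of the Villain model on $\T$, and we state the correlation inequalities for that model.

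\subsection{Spin waves, charges, and winding numbers}\label{s:31}

Let $\mu$ be the probability measure on $(-\pi,\pi]^{\T}\times\Z^{\Ed}$ with density
\begin{align*}
p(\theta,m)\propto\exp\Big(-\frac\beta2\|d\theta+2\pi m\|^2\Big).
\end{align*}
We write $P$, $E$, $\Var$, and $\Cov$ for probability, expectation, variance, and covariance under $\mu$. The marginal of $\theta$ is the Villain model on $\T$. We set $\tau(z)=\tau_\T(0,z)$ and regard $\tau$ as a periodic function on $\Z^2$. With $a'=1-a$, let
\begin{align*}
q=dm,\qquad Y=\langle a,m\rangle,\qquad Y'=\langle a',m\rangle,\qquad h=\frac{2\pi}{L^2}(Y,Y')\in\R^2 .
\end{align*}
Let $\Pi$ be the orthogonal projection of the one-forms onto $\ker d$. This kernel is the orthogonal sum of $d\R^\T$, $\R a$, and $\R a'$. The field of $q\in\Conf$ is $A(q)=2\pi d^*(-\Delta)^{-1}q$. It satisfies
\begin{align}\label{:3a}
dA(q)=2\pi q,\qquad\tfrac12\|A(q)\|^2=H(q),\qquad A(dm)=2\pi(m-\Pi m).
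\end{align}

For $x\in\T$ and $z\in\Z^2$, a path from $x$ to $x+z$ means the projection to $\T$ of a path in $\Z^2$ that starts above $x$ and has displacement $z$. We identify a path with the one-form $\gamma$ that counts its signed traversals. Two paths from $x$ to $x+z$ differ by an integer combination of face boundaries. Hence $\Pi\gamma$ does not depend on the choice of the path, and neither does the angle
\begin{align*}
\vartheta_{x,z}(q)=\langle\gamma,A(q)\rangle\pmod{2\pi}.
\end{align*}
Finally, let
\begin{align}\label{:3b}
\G(z)=\frac1{L^2}\sum_{k\ne0}\frac{|e^{ik\cdot z}-1|^2}{\lambda(k)},\qquad s(z)=e^{-\G(z)/(2\beta)},
\end{align}
where $k\in(2\pi/L)\T$ and $\lambda(k)=|e^{ik_1}-1|^2+|e^{ik_2}-1|^2$.

\begin{lemma}\label{l:31}
\thetag{1} $c\,\nu(q)\le P(dm=q)\le C\nu(q)$ for all $q\in\Conf$.
\\\thetag{2} $E[|h|^2]\le CL^{-2}$ and $\Var(Y|q)\ge cL^2$.
\\\thetag{3} $Y-E[Y|q]=g(Y)$ for an odd function $g$ on $\R$ with $|g'|\le C$.
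\\\thetag{4} For $x\in\T$ and $z\in\Z^2$,
\begin{align}\label{:3c}
E[e^{i(\theta_{x+z}-\theta_x)}|q,h]=s(z)\,e^{i\vartheta_{x,z}(q)+ih\cdot z}.
\end{align}
Moreover, $\tau/s$ is a positive definite function on $\Z^2$.
\end{lemma}
\begin{proof}
We have the orthogonal decomposition
\begin{align}\label{:3d}
d\theta+2\pi m=d\phi+(h_1a+h_2a')+A(q),
\end{align}
where $\phi\in\R^\T$ has mean zero. The triple $(q,Y,Y')$ labels the cosets of $d\Z^\T$ in $\Z^{\Ed}$. Each $q\in\Conf$ occurs, and for fixed $q$ the pair $(Y,Y')$ runs over a coset of $L\Z^2$.

Within one coset, write $m=m_0+dn$ with $n\in\Z^\T$ and $n_0=0$. Then $\theta+2\pi n$ runs, with the Lebesgue measure, over all real functions whose value at $0$ lies in $(-\pi,\pi]$. It follows that $\phi$ is a Gaussian field with density proportional to $e^{-\beta\|d\phi\|^2/2}$ and is independent of $(q,Y,Y')$. The weight of $(q,Y,Y')$ is
\begin{align}\label{:3e}
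e^{-\beta H(q)}e^{-2\pi^2\beta(Y^2+Y'^2)/L^2}.
\end{align}

For $t\in\R$, consider the measure on $t+\Z$ with weights $e^{-2\pi^2\beta u^2}$, $u\in t+\Z$. Its total mass, and the mean $\varrho(t)$ and the variance of its normalization, are smooth $1$-periodic functions of $t$. The mass and the variance are positive, and $\varrho$ is odd. Together with \eqref{:3e}, this gives \thetag{1}--\thetag{3} with $g(y)=y-L\varrho(y/L)$.

Summing \eqref{:3d} along a path, we obtain
\begin{align*}
\theta_{x+z}-\theta_x=\phi_{x+z}-\phi_x+h\cdot z+\vartheta_{x,z}(q)\pmod{2\pi}.
\end{align*}
Because $\Var(\phi_{x+z}-\phi_x)=\G(z)/\beta$, we have \eqref{:3c}. The same identity gives $(\tau/s)(y-x)=E[\zeta_y\overline{\zeta_x}]$ with $\zeta_x=e^{i(\theta_x-\phi_x)}$. Thus $\tau/s$ is positive definite.
\end{proof}

Let $\eta=1/(2\pi\beta)$. The standard asymptotics of $\G$ (see Subsection \ref{s:72}) give
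\begin{align}\label{:3f}
c(1+|z|)^{-\eta}\le s(z)\le C(1+|z|)^{-\eta}\quad\text{ for }|z|\le L/2 .
\end{align}

\subsection{Correlation inequalities}\label{s:32}

The following inequalities are known for plane rotators and pass to the Villain model. We give the sources in Subsection \ref{s:71}.

\begin{lemma}\label{l:32}
The Villain model on a finite graph $G$ has the following properties.
\\\thetag{1} $\tau_G$ is non-negative and non-decreasing in $G$ and in $\beta$.
\\\thetag{2} For all vertices $x,y,x',y'$,
\begin{align*}
0\le\Cov\big(\cos(\theta_x-\theta_y),\cos(\theta_{x'}-\theta_{y'})\big)
\le\tau_G(x,x')\tau_G(y,y')+\tau_G(x,y')\tau_G(y,x').
\end{align*}
\thetag{3} If $G=B_n$ and $1\le r\le|z|\le n$, then $\tau_G(0,z)\le\sum_{y\in\partial B_r}\tau_{B_r}(0,y)\tau_G(y,z)$.
\\\thetag{4} If $G=B_r$, then the conditional expectation of $\sin\theta_0$, given any values of the angles on $\partial B_r$, has modulus at most $\Phi_\beta(r)$.
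\end{lemma}

\begin{lemma}\label{l:33}
\thetag{1} If $\beta<\beta_c$, then $\Phi_\beta(r)\le Ce^{-cr}$.
\\\thetag{2} If $\beta\ge\beta_c$, then $\xi(\beta)=\infty$. Moreover, $\xi(\beta)\to\infty$ as $\beta\uparrow\beta_c$.
\end{lemma}
\begin{proof}
Claim \thetag{1} follows from Lemma \ref{l:32}\thetag{1}. Suppose that $\Phi_\beta(r)<1$ for some $r$. By continuity, $\Phi_{\beta'}(r)<1$ for some $\beta'>\beta$. Letting $n\to\infty$ in Lemma \ref{l:32}\thetag{3} and iterating, we obtain $\tau_{\Z^2}(0,z)\le\Phi_{\beta'}(r)^{\lfloor|z|/r\rfloor}$ at $\beta'$. Hence $\beta<\beta_c$. We thus have $\Phi_\beta(r)\ge1$ for all $r$ and all $\beta\ge\beta_c$. This and the continuity of each $\Phi_\beta(r)$ at $\beta_c$ give \thetag{2}.
\end{proof}

\section{Trial functions for the vanishing of the conductivity}\label{s:4}

The purpose of this section is Proposition \ref{p:41}, which provides a function $F$ with small $\Q(F)$. Throughout the section, $\ell$ is a number such that
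\begin{align}\label{:4a}
\ell_0\le\ell<\xi(\beta),\qquad\ell^3\le L,
\end{align}
where $\ell_0\ge3$ is a large constant fixed in Lemma \ref{l:42}. In particular, $4\ell<L/2$.

\subsection{Regular scales}\label{s:41}

We call $1,2,4,\ldots$ dyadic numbers. Let
\begin{align*}
\chi(r)=\sum_{z\in B_r}\tau(z),\qquad\kappa=\min\{\eta,1/4\}.
\end{align*}
From Lemma \ref{l:32}\thetag{1} and \eqref{:4a}, we have
\begin{align}\label{:4b}
\chi(R)\ge\sum_{r=1}^R\Phi_\beta(r)\ge R/2\quad\text{ for integers }1\le R\le\ell .
\end{align}

\begin{lemma}\label{l:41}
For dyadic $r\le r'<L/2$, we have $\chi(r')\le C(r'/r)^{2-\kappa}\chi(r)$.
\end{lemma}
\begin{proof}
The function $v=\tau/s$ is non-negative and positive definite. Let $D=B_{\lfloor r/2\rfloor}$. Then $\frac14|D|1_D\le1_D*1_D\le|D|1_{B_r}$. The Cauchy--Schwarz inequality for the kernel $v(x-y)$ gives, for each $z\in\Z^2$,
\begin{align*}
\frac{|D|}4\sum_{y\in z+D}v(y)\le\sum_{x,y\in D}v(z+x-y)\le\sum_{x,y\in D}v(x-y)\le|D|\sum_{y\in B_r}v(y).
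\end{align*}
Let $u$ be dyadic with $r\le u<r'$. We cover $B_{2u}$ by $C(u/r)^2$ translates of $D$ and use \eqref{:3f} twice. Then
\begin{align*}
\chi(2u)-\chi(u)\le Cu^{-\eta}\Big(\frac ur\Big)^2\sum_{y\in B_r}v(y)\le C\Big(\frac ur\Big)^{2-\eta}\chi(r)\le C\Big(\frac ur\Big)^{2-\kappa}\chi(r).
\end{align*}
Summing over $u$, we obtain the claim.
\end{proof}

\begin{definition}
A dyadic number $R$ with $2\le R\le\ell$ is called a regular scale if
\begin{align}\label{:4c}
\chi(u)\le(u/R)^{1/2}\chi(R)\quad\text{ for all dyadic }u\le R .
\end{align}
We denote the set of regular scales by $\mathcal{R}$.
\end{definition}

\begin{lemma}\label{l:42}
If $\ell_0$ is large enough, then $|\mathcal{R}|\ge c\log\ell$.
\end{lemma}
\begin{proof}
Let $M_j=\max_{0\le i\le j}2^{-i/2}\chi(2^i)$ for $2^j\le\ell$. We have $M_0\le9$, and $M_j\le CM_{j-1}$ by Lemma \ref{l:41}. If $M_j>M_{j-1}$, then $2^j\in\mathcal{R}$. Hence $M_j\le9C^{|\mathcal{R}|}$. On the other hand, $M_j\ge2^{j/2-1}$ by \eqref{:4b}. We conclude by taking $j=\lfloor\log_2\ell\rfloor$.
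\end{proof}

\subsection{Response of the trial functions to a jump}\label{s:42}

Let $R\in\mathcal{R}$ and $\mathbb{A}_R=B_R\setminus B_{R/2}$. We set
\begin{align*}
k_R(z)=\frac{z_1}{N_R}1_{\mathbb{A}_R}(z),\qquad N_R=\sum_{z\in\mathbb{A}_R}z_1^2\,\tau(z).
\end{align*}
By the symmetry of $\tau$ and \eqref{:4c}, we have $N_R\ge(R^2/8)\{\chi(R)-\chi(R/2)\}\ge cR^2\chi(R)$. This and \eqref{:4b} give
\begin{align}\label{:4d}
|k_R(z)|\le\frac{C}{R\chi(R)},\qquad\sum_z|k_R(z)|\le C .
\end{align}
The trial function at scale $R$ is the bounded function on $\Conf$ given by
\begin{align}\label{:4e}
F_R(q)=-\frac1{2\pi}\sum_{x\in\T}\sum_zk_R(z)s(z)\sin\vartheta_{x,z}(q).
\end{align}
By \eqref{:3c}, it is a multiple of the conditional expectation of \eqref{:1h}, with the small vector $h$ omitted.

To describe $\nabla_eF_R$, we spread out the path from $x$ to $x+z$. For $y,y'\in\Z^2$, fix a monotone lattice path $[y,y']$ that stays within distance $2$ of the segment from $y$ to $y'$. For $z\in\mathbb{A}_R$, let $\bar\gamma_{0,z}$ be the average over $u\in B_R$ of the path $[0,u]$ followed by $[u,z]$. Let $\bar\gamma_{x,z}$ be its translate by $x$. We define the one-forms
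\begin{align*}
\mathcal{B}_R(q)&=\sum_{x,z}k_R(z)s(z)\cos(\vartheta_{x,z}(q))\,\bar\gamma_{x,z},\\
b_R(\theta)&=\sum_{x,z}k_R(z)\cos(\theta_{x+z}-\theta_x)\,\bar\gamma_{x,z}.
\end{align*}

\begin{lemma}\label{l:43}
For all $q\in\Conf$ and $e\in\Ed$,
\begin{align*}
|\nabla_eF_R(q)-(\Pi\mathcal{B}_R(q))_e|\le CR^{-\eta}\log R .
\end{align*}
\end{lemma}
\begin{proof}
Let $\psi_{x,z}=2\pi\langle\bar\gamma_{x,z},\Pi\delta_e\rangle$. This number is unchanged if we replace $\bar\gamma_{x,z}$ by any path from $x$ to $x+z$. Hence \eqref{:3a} gives
\begin{align*}
\vartheta_{x,z}(q+d\delta_e)=\vartheta_{x,z}(q)-\psi_{x,z}\pmod{2\pi}.
\end{align*}
We expand each sine in \eqref{:4e}. The first-order terms add up to $\langle\mathcal{B}_R(q),\Pi\delta_e\rangle$. Therefore,
\begin{align}\label{:4f}
|\nabla_eF_R(q)-(\Pi\mathcal{B}_R(q))_e|\le\frac1{4\pi}\sum_z|k_R(z)|s(z)\sum_x\psi_{x,z}^2 .
\end{align}
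Let $e$ point in the $j$th direction. Then $\Pi\delta_e$ is the sum of $df$, where $f=(-\Delta)^{-1}d^*\delta_e$, and the one-form equal to $L^{-2}$ on the edges parallel to $e$. Thus $\psi_{x,z}=2\pi(f_{x+z}-f_x+L^{-2}z_j)$. By Parseval's identity,
\begin{align*}
\sum_x(f_{x+z}-f_x)^2=\frac1{L^2}\sum_{k\ne0}\frac{|e^{ik\cdot z}-1|^2|e^{ik_j}-1|^2}{\lambda(k)^2}\le\G(z).
\end{align*}
From this and \eqref{:3f}, we have $\sum_x\psi_{x,z}^2\le C\log R$ and $s(z)\le CR^{-\eta}$ for $z\in\mathbb{A}_R$. Putting these bounds and \eqref{:4d} into \eqref{:4f}, we obtain the claim.
\end{proof}

\begin{lemma}\label{l:44}
For each $e\in\Ed$, we have $E[(b_R)_e]=a_e$ and
\begin{align}\label{:4g}
\big|(\mathcal{B}_R(q))_e-E[(b_R)_e|q,h]\big|\le CR^2|h| .
\end{align}
If $e$ starts at the origin, then $(b_R)_e=\sum_{x,y\in B_{2R}}\alpha_R(x,y)\cos(\theta_y-\theta_x)$ with
\begin{align}\label{:4h}
|\alpha_R(x,y)|\le\frac{C\rho_R(x)\rho_R(y)}{\chi(R)},\qquad\rho_R(x)=\frac{1_{B_{2R}}(x)}{1+|x|}.
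\end{align}
\end{lemma}
\begin{proof}
If $e$ points in the $j$th direction, then $\sum_x(\bar\gamma_{x,z})_e=z_j$. Hence $E[(b_R)_e]=\sum_zk_R(z)z_j\tau(z)$. This equals $1$ for $j=1$ by the choice of $N_R$, and $0$ for $j=2$ by symmetry.

Let $e$ start at the origin. Then $\alpha_R(x,y)=k_R(y-x)(\bar\gamma_{x,y-x})_e$, which vanishes unless $x,y\in B_{2R}$. Consider an edge at distance $r$ from $0$, where $1\le r\le2R$. If $[0,u]$ uses this edge, then $u$ lies in a fixed cone with apex $0$ and angle $C/r$. This cone contains at most $CR^2/r$ points of $B_R$. The same argument applies to $[u,z]$ with apex $z$. Therefore, for $x,y\in B_{2R}$,
\begin{align*}
|(\bar\gamma_{x,y-x})_e|\le\frac{C}{1+|x|}+\frac{C}{1+|y|}\le CR\,\rho_R(x)\rho_R(y).
\end{align*}
This and \eqref{:4d} give \eqref{:4h}. From \eqref{:4h} and \eqref{:4b}, we have $\sum_{x,y}|\alpha_R(x,y)|\le CR^2/\chi(R)\le CR$. The same bound holds for every edge by translation. Because $|h\cdot z|\le2R|h|$ on $\mathbb{A}_R$, \eqref{:4g} follows from \eqref{:3c}.
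\end{proof}

\subsection{Decorrelation of different scales}\label{s:43}

\begin{lemma}\label{l:45}
For $R\le R'$ in $\mathcal{R}$ and $e\in\Ed$,
\begin{align*}
|\Cov((b_R)_e,(b_{R'})_e)|\le C(R/R')^{\kappa}.
\end{align*}
\end{lemma}
\begin{proof}
We may assume that $e$ starts at the origin. From \eqref{:4h} and Lemma \ref{l:32}\thetag{2},
\begin{align}\label{:4i}
|\Cov((b_R)_e,(b_{R'})_e)|\le\frac{C\,\Sigma^2}{\chi(R)\chi(R')},\qquad
\Sigma=\sum_{x,x'}\rho_R(x)\rho_{R'}(x')\tau(x-x').
\end{align}
In the rest of the proof, $r$, $r'$, and $u$ are dyadic. We have $\rho_R\le C\sum_{r\le R}r^{-1}1_{B_{2r}}$. With $u=\max\{r,r'\}$, Lemma \ref{l:41} gives
\begin{align*}
\frac1{rr'}\sum_{x\in B_{2r}}\sum_{x'\in B_{2r'}}\tau(x-x')\le C\frac{\min\{r,r'\}}{u}\chi(4u)\le C\frac{\min\{r,r'\}}{u}\chi(u).
\end{align*}
If $r\le R$, then $\min\{r,r'\}\le\min\{u,R\}$. Summing first with $u$ fixed, we obtain
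\begin{align}\label{:4j}
\Sigma\le C\sum_{u\le R}\chi(u)+C\sum_{R<u\le R'}\frac Ru\,\chi(u).
\end{align}
Let $X=\{\chi(R)\chi(R')\}^{1/2}$. For $u\le R$, the geometric mean of \eqref{:4c} for $R$ and \eqref{:4c} for $R'$ is
\begin{align*}
\chi(u)\le(u/R)^{1/2}(R/R')^{1/4}X .
\end{align*}
For $R<u\le R'$, the geometric mean of Lemma \ref{l:41} and \eqref{:4c} for $R'$ gives
\begin{align*}
\frac Ru\,\chi(u)\le C\Big(\frac Ru\Big)^{\kappa/2}\Big(\frac u{R'}\Big)^{1/4}X
=C\Big(\frac R{R'}\Big)^{\kappa/2}\Big(\frac u{R'}\Big)^{1/4-\kappa/2}X .
\end{align*}
Because $\kappa\le1/4$, both sums in \eqref{:4j} are at most $C(R/R')^{\kappa/2}X$. This and \eqref{:4i} complete the proof.
\end{proof}

\subsection{Size and energy of the trial functions}\label{s:44}

The next lemma allows us to let $L\to\infty$ before $t\to\infty$.

\begin{lemma}\label{l:46}
For $R\in\mathcal{R}$, we have $\|F_R\|_{L^2(\nu)}^2\le e^{CR}L^2$.
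\end{lemma}
\begin{proof}
Let $U=\sum_{x,z}k_R(z)\sin(\theta_{x+z}-\theta_x)$. From \eqref{:3c} and \eqref{:4d}, we have $|2\pi F_R(q)+E[U|q,h]|\le CL^2R|h|$. Lemma \ref{l:31}\thetag{1} and \thetag{2} then give
\begin{align}\label{:4k}
\|F_R\|^2_{L^2(\nu)}\le CE[U^2]+CR^2L^2 .
\end{align}

Let $\hat E$ be the expectation over the one-forms $n\in\Z^{\Ed}$ with $d^*n=0$, weighted by $e^{-\|n\|^2/(2\beta)}$. The Fourier coefficients of $w$ are proportional to $e^{-j^2/(2\beta)}$. Expanding each factor in \eqref{:1c} and integrating, we obtain for $\gamma\in\Z^{\Ed}$
\begin{align}\label{:4l}
E[\cos\langle\gamma,d\theta\rangle]=e^{-\|\gamma\|^2/(2\beta)}\hat E[\cosh(\langle\gamma,n\rangle/\beta)].
\end{align}
Let $S_\gamma=e^{-\|\gamma\|^2/(2\beta)}\sinh(\langle\gamma,n\rangle/\beta)$ and
\begin{align*}
\Gamma(\gamma,\gamma')=E[\sin\langle\gamma,d\theta\rangle\sin\langle\gamma',d\theta\rangle]+\hat E[S_\gamma S_{\gamma'}].
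\end{align*}
Applying \eqref{:4l} to $\gamma\pm\gamma'$, we see that $\Gamma(\gamma,\gamma')=0$ if $\gamma$ and $\gamma'$ have disjoint supports. Applying it to $2\gamma$, we see that $\hat E[S_\gamma^2]\le e^{\|\gamma\|^2/\beta}$.

Let $\gamma_{x,z}$ be a monotone path from $x$ to $x+z$. Then $\|\gamma_{x,z}\|^2\le2R$ for $z\in\mathbb{A}_R$. For given $x$, the paths $\gamma_{x,z}$ and $\gamma_{x',z'}$ are disjoint except for at most $CR^2$ values of $x'$. Using \eqref{:4d}, we obtain
\begin{align*}
E[U^2]+\hat E\Big[\Big(\sum_{x,z}k_R(z)S_{\gamma_{x,z}}\Big)^2\Big]
&=\sum_{x,z,x',z'}k_R(z)k_R(z')\Gamma(\gamma_{x,z},\gamma_{x',z'})\\
&\le CR^2e^{2R/\beta}L^2 .
\end{align*}
The second term on the left is non-negative. The claim thus follows from \eqref{:4k}.
\end{proof}

\begin{proposition}\label{p:41}
Assume \eqref{:4a}, and let $F=|\mathcal{R}|^{-1}\sum_{R\in\mathcal{R}}F_R$. Then
\begin{align*}
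\Q(F)\le\frac{CL^2}{\log\ell},\qquad\|F\|_{L^2(\nu)}^2\le e^{C_1\ell}L^2,
\end{align*}
where $C_1\ge1$ is a constant.
\end{proposition}
\begin{proof}
The second bound follows from Lemma \ref{l:46}. Let $\mathcal{B}$ and $b$ be the averages of $\mathcal{B}_R$ and $b_R$ over $\mathcal{R}$. The sum of $R^{-\eta}\log R$ over dyadic $R$ is finite. Because $\Pi a=a$ and $\Pi$ is a contraction, Lemma \ref{l:43} gives
\begin{align*}
\sum_e\{a_e-\nabla_eF(q)\}^2\le2\|a-\mathcal{B}(q)\|^2+\frac{CL^2}{|\mathcal{R}|^2}.
\end{align*}
From Lemma \ref{l:44}, Jensen's inequality, Lemma \ref{l:45}, and Lemma \ref{l:31}\thetag{2},
\begin{align*}
E[(a_e-\mathcal{B}(q)_e)^2]\le2\Var(b_e)+C\ell^4E[|h|^2]\le\frac C{|\mathcal{R}|}+\frac{C\ell^4}{L^2}.
\end{align*}
By Lemma \ref{l:31}\thetag{1}, the same bound holds for the expectation under $\nu$. Because the rates are bounded and $\ell^3\le L$, we obtain $\Q(F)\le CL^2(|\mathcal{R}|^{-1}+\ell^{-2})$. Lemma \ref{l:42} completes the proof.
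\end{proof}

\section{Reflection clusters in the plasma phase}\label{s:5}

In this section, we fix $\beta<\beta_c$. Our purpose is Proposition \ref{p:51}, which bounds a covariance involving the winding number in terms of $\Q(F)$. For $D\subset\T$, let $\theta^D$ be obtained from $\theta$ by changing the signs of the angles in $D$. We set $\partial_xf(\theta)=f(\theta^{\{x\}})-f(\theta)$. We ignore the null set on which some angle equals $0$ or $\pi$.

\subsection{Volume of the reflection clusters}\label{s:51}

By the Jacobi triple product formula, $w(t)$ is proportional to
\begin{align*}
\prod_{j\ge1}(1+2u^{2j-1}\cos t+u^{4j-2}),\qquad u=e^{-1/(2\beta)}.
\end{align*}
Thus $w$ is a positive increasing function of $\cos t$. For $e=(x,y)$, let
\begin{align*}
w_e^0=w(|\theta_x|+|\theta_y|),\qquad w_e^1=w(\theta_x-\theta_y)-w_e^0 .
\end{align*}
Then $w^1_e\ge0$, and $w_e^1=0$ if $\theta_x$ and $\theta_y$ have opposite signs. We enlarge the probability space by a random set of edges $\omega\subset\Ed$ such that $(\theta,\omega)$ has density proportional to
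\begin{align}\label{:5a}
\prod_{e\notin\omega}w_e^0\prod_{e\in\omega}w_e^1 .
\end{align}
The marginal of $\theta$ is still the Villain model. Given $\omega$ and $|\theta|=(|\theta_x|)_{x\in\T}$, the sign of $\theta$ is constant on each connected component of $(\T,\omega)$, and these signs are independent and uniform. We call the components clusters, and denote the cluster of $x$ by $K_x$.

\begin{lemma}\label{l:51}
We have $P(|K_x|\ge n)\le Ce^{-cn}$ for all $L$, $x$, and $n$.
\end{lemma}
\begin{proof}
Let $r$ be a large integer to be chosen, and let $\Phi=\Phi_\beta(r)$. We may assume $L>2r+1$, because $|K_x|\le L^2$. Until we choose $r$, the constants do not depend on it.

Let $I\subset\T$ consist of an even number of points at mutual distances greater than $2r$. Averaging over the signs of the clusters, we obtain
\begin{align}\label{:5b}
E\Big[\prod_{y\in I}|\sin\theta_y|\,;\ I\text{ lies in one cluster}\Big]\le E\Big[\prod_{y\in I}\sin\theta_y\Big]\le\Phi^{|I|}.
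\end{align}
For the second inequality, we condition on the angles outside the boxes $y+B_{r-1}$, $y\in I$. The factors are then independent, and Lemma \ref{l:32}\thetag{4} applies to each of them. Moreover, the conditional density of one angle given all the others is bounded. Hence, for $\delta>0$,
\begin{align}\label{:5c}
P(|\sin\theta_y|<\delta\text{ for all }y\in I)\le(C\delta)^{|I|}.
\end{align}

Now let $|I|=k$ be a multiple of $4$, and let $\delta=\Phi^{1/2}$. Either $k/2$ points of $I$ satisfy $|\sin\theta_y|\ge\delta$, or $k/2$ points satisfy $|\sin\theta_y|<\delta$. Applying \eqref{:5b} and \eqref{:5c} to the subsets of size $k/2$, we obtain
\begin{align}\label{:5d}
P(I\text{ lies in one cluster})\le2^k\{(\Phi/\delta)^{k/2}+(C\delta)^{k/2}\}\le(C\Phi^{1/4})^k .
\end{align}

Suppose that $|K_x|>k(4r+1)^2$. Because $K_x$ is connected, we can choose $x_1=x,x_2,\ldots,x_k$ in $K_x$ successively, so that each new point is at distance exactly $2r+1$ from the set of earlier points. The set $\{x_1,\ldots,x_k\}$ is connected in the graph that joins points at distance at most $2r+1$. This graph has degree at most $Cr^2$, so that there are at most $(Cr^2)^k$ such sets. From \eqref{:5d},
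\begin{align*}
P(|K_x|>k(4r+1)^2)\le(Cr^2\Phi_\beta(r)^{1/4})^k .
\end{align*}
By Lemma \ref{l:33}\thetag{1}, we can choose $r$ such that the right-hand side is at most $2^{-k}$.
\end{proof}

\subsection{Reflecting a cluster one site at a time}\label{s:52}

\begin{lemma}\label{l:52}
Each $K\subset\T$ with $|K|=n$ has an ordering with the following property. For every initial segment $D$, at most $24\sqrt n$ edges join $D$ to $K\setminus D$.
\end{lemma}
\begin{proof}
We call a column of $\T$ light if it contains at most $\sqrt n$ points of $K$, and heavy otherwise. There are at most $\sqrt n$ heavy columns. There is at least one light column because $n/L\le\sqrt n$. Starting from a light column and going once around the torus, we divide the columns into blocks. Each block is either a single light column or a maximal run of heavy columns. We order $K$ block by block, and row by row within each block.

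Let $D$ be a non-empty initial segment, and consider the block and the row of its last point. If this block is light, then each edge from $D$ to $K\setminus D$ has an endpoint in this block or in the starting column. If the block is heavy, then each such edge has an endpoint in one of six sets. These are the starting column, the two light columns next to the block, and the first, current, and preceding rows of the block. Each of these sets contains at most $\sqrt n$ points of $K$, and each point has four edges.
\end{proof}

\begin{lemma}\label{l:53}
For each bounded measurable function $f$ of $\theta$,
\begin{align*}
\sum_{x\in\T}E\big[|f(\theta^{K_x})-f(\theta)|\big]\le C\sum_{y\in\T}E[(\partial_yf)^2]^{1/2}.
\end{align*}
\end{lemma}
\begin{proof}
We fix an ordering as in Lemma \ref{l:52} for each subset of $\T$. Fix $x$ and $0\le j<n$. On the event $\{|K_x|=n\}$, let $D_j$ be the set of the first $j$ points of $K_x$. Let $S$ be the set of the edges of $\omega$ with exactly one endpoint in $D_j$. Then $|S|\le24\sqrt n$, and $S$ lies within distance $n$ of $x$. Hence $S$ takes at most $e^{C\sqrt n\log(n+1)}$ values.

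On the part of $\{|K_x|=n\}$ where $S$ has a given value, consider the map
\begin{align*}
(\theta,\omega)\longmapsto(\theta^{D_j},\omega\setminus S).
\end{align*}
It is injective, because we recover successively $\omega$, $K_x$, $D_j$, and $\theta$ from the image. It preserves the product of the Lebesgue and counting measures. The factors in \eqref{:5a} for $e\notin S$ do not change. Indeed, $w_e^0$ depends only on $|\theta|$, and an edge of $\omega\setminus S$ has both or neither of its endpoints in $D_j$. For $e\in S$, a factor at most $\max w$ is replaced by a factor at least $\min w$. Summing over the values of $S$, we obtain for all $\varphi\ge0$
\begin{align}\label{:5e}
E[\varphi(\theta^{D_j})\,;\ |K_x|=n]\le M_nE[\varphi(\theta)],\qquad M_n=e^{C\sqrt n\log(n+1)}.
\end{align}

On $\{|K_x|=n\}$, a telescoping sum gives
\begin{align*}
|f(\theta^{K_x})-f(\theta)|\le\sum_{j=0}^{n-1}\sum_{y\in x+B_n}|\partial_yf(\theta^{D_j})| .
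\end{align*}
We take the expectation and use the Cauchy--Schwarz inequality and \eqref{:5e}. Summing over $n$ and $x$, we bound the left-hand side of the claim by
\begin{align*}
\Big\{\sum_{n\ge1}n(2n+1)^2M_n^{1/2}P(|K_0|=n)^{1/2}\Big\}\sum_{y\in\T}E[(\partial_yf)^2]^{1/2}.
\end{align*}
By Lemma \ref{l:51}, the series is bounded uniformly in $L$.
\end{proof}

\begin{lemma}\label{l:54}
Let $f$ and $\varphi$ be bounded measurable functions of $\theta$. Assume that $\varphi(-\theta)=-\varphi(\theta)$ and that $|\partial_y\varphi|\le1$ for all $y$. Then
\begin{align*}
|E[\varphi f]|\le CL\Big\{\sum_{y\in\T}E[(\partial_yf)^2]\Big\}^{1/2}.
\end{align*}
\end{lemma}
\begin{proof}
We condition on $(|\theta|,\omega)$, and write $E'$ for the conditional expectation. Because $\varphi$ is odd, $E'[\varphi]=0$. We reveal the signs of the clusters one at a time. The martingale difference of $f$ associated with a cluster $K$ is a conditional expectation of $\{f(\theta)-f(\theta^K)\}/2$. The same holds for $\varphi$, whose martingale difference is therefore at most $|K|/2$ in modulus. By the orthogonality of martingale differences,
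\begin{align*}
|E'[\varphi f]|\le\frac14\sum_K|K|\,E'[|f(\theta^K)-f(\theta)|]=\frac14\sum_{x\in\T}E'[|f(\theta^{K_x})-f(\theta)|].
\end{align*}
We take the expectation, and apply Lemma \ref{l:53} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A covariance inequality for the winding number}\label{s:53}

We now return from the spins to the charges. For $|t|\le1$, let $\pi_t$ be the probability measure on $\Z$ with $\pi_t(j)\propto e^{-2\pi^2\beta(j+t)^2}$. Given $\theta$, the variables $m_e$ are independent, and $m_e$ has law $\pi_t$ with $t=(d\theta)_e/(2\pi)$. Uniformly in $|t|,|t'|\le1$, we have
\begin{gather}\label{:5f}
\sum_jj^2\pi_t(j)\le C,\qquad\sum_j\frac{\pi_{t'}(j)^2}{\pi_t(j)}\le C,\\
\label{:5g}
\Var_{\pi_t}(f)\le C\sum_j\min\{\pi_t(j),\pi_t(j+1)\}\{f(j+1)-f(j)\}^2 .
\end{gather}
See Subsection \ref{s:73} for the proof.

\begin{proposition}\label{p:51}
Let $\beta<\beta_c$, and let $F$ be a bounded function on $\Conf$. Let $Z=Y-E[Y|q]$ and $W=Y-F(q)$. Then
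\begin{align*}
|E[ZW]|\le CL\,\Q(F)^{1/2}.
\end{align*}
\end{proposition}
\begin{proof}
Both $Z$ and $W$ are functions of $m$, and
\begin{align*}
W(m+\delta_e)-W(m)=a_e-\nabla_eF(dm).
\end{align*}
Let $\Var_e$ be the conditional variance given $\theta$ and $(m_{e'})_{e'\ne e}$. Let $\mathcal{D}=\sum_eE[\Var_e(W)]$. From \eqref{:5g}, Lemma \ref{l:31}\thetag{1}, and (\textbf{A2}), we obtain
\begin{align}\notag
\mathcal{D}&\le C\sum_{e,m}\int\min\{p(\theta,m),p(\theta,m+\delta_e)\}\{a_e-\nabla_eF(dm)\}^2\prod_x\mathrm{d}\theta_x\\
\notag
&\le C\sum_{e,q}\min\{P(dm=q),P(dm=q+d\delta_e)\}\{a_e-\nabla_eF(q)\}^2\\
\label{:5h}
&\le C\Q(F).
\end{align}

Let $\bar Z=E[Z|\theta]$ and $\bar W=E[W|\theta]$. These functions are bounded, and
\begin{align}\label{:5i}
E[ZW]=E[\Cov(Z,W|\theta)]+E[\bar Z\bar W].
\end{align}
By Lemma \ref{l:31}\thetag{3} and \eqref{:5f}, we have $\Var(Z|\theta)\le C\Var(Y|\theta)\le CL^2$. By the Efron--Stein inequality, $E[\Var(W|\theta)]\le\mathcal{D}$. The first term in \eqref{:5i} is thus at most $CL\mathcal{D}^{1/2}$ in modulus.

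We apply Lemma \ref{l:54} to the second term. The map $(\theta,m)\mapsto(-\theta,-m)$ preserves $\mu$, and $Z=g(Y)$ with $g$ odd. Hence $\bar Z$ is odd. A change of the sign of $\theta_y$ affects the conditional law of $m_e$ only for the four edges $e$ at $y$. We couple the two conditional laws so that all the other coordinates agree. From $|g'|\le C$ and \eqref{:5f}, we then obtain $|\partial_y\bar Z|\le C$.

To estimate $\partial_y\bar W$, fix $\theta$ and the values of $m$ off these four edges. Let $\Lambda$ be the density of the law of $(m_e)_{e\ni y}$ given $\theta^{\{y\}}$ with respect to its law given $\theta$. The difference of the two expectations of $W$ is the covariance of $W$ and $\Lambda$ under the latter law. The second moment of $\Lambda$ is bounded by \eqref{:5f}. We apply the Cauchy--Schwarz and Efron--Stein inequalities, and then average over the remaining coordinates of $m$. This gives
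\begin{align*}
(\partial_y\bar W(\theta))^2\le C\sum_{e\ni y}E[\Var_e(W)|\theta].
\end{align*}
Hence $\sum_yE[(\partial_y\bar W)^2]\le C\mathcal{D}$, and Lemma \ref{l:54} gives $|E[\bar Z\bar W]|\le CL\mathcal{D}^{1/2}$. The claim now follows from \eqref{:5h} and \eqref{:5i}.
\end{proof}

\section{Proofs of Theorems \ref{t:1} and \ref{t:2}}\label{s:6}

In this section, we put Propositions \ref{p:41} and \ref{p:51} into Lemma \ref{l:21}.

\begin{proof}[Proof of Theorem \ref{t:2}]
Let $C_1$ be as in Proposition \ref{p:41}. We set
\begin{align*}
M=\min\{L,\xi(\beta),\log t\},\qquad\ell=\min\Big\{L^{1/3},\frac{\xi(\beta)}2,\frac{\log t}{2C_1}\Big\}.
\end{align*}
If $\ell<\ell_0$, then $M\le C$, and \eqref{:1e} follows from $\sigma_L(t)\le c_0$. If $\ell\ge\ell_0$, then \eqref{:4a} holds and $\log\ell\ge c\log(2+M)$. From \eqref{:2a} and Proposition \ref{p:41},
\begin{align*}
\sigma_L(t)\le\frac C{\log\ell}+\frac4{\sqrt t}\le\frac C{\log(2+M)}.
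\end{align*}
The constants are uniform for $\beta\in I$, so that we have \eqref{:1e}. Letting $t\to\infty$ and then $L\to\infty$, we obtain $\limsup_L\sigma_L\le C/\log(2+\xi(\beta))$. This and Lemma \ref{l:33}\thetag{2} give \eqref{:1f}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Let $\beta<\beta_c$, and let $F$, $Z$, and $W$ be as in Proposition \ref{p:51}. Because $E[Z|q]=0$, Lemma \ref{l:31}\thetag{2} gives
\begin{align*}
E[ZW]=E[ZY]=E[\Var(Y|q)]\ge cL^2 .
\end{align*}
Proposition \ref{p:51} then gives $\Q(F)\ge cL^2$ for all bounded $F$. From this and Lemma \ref{l:21}, we obtain \thetag{1}.

If $\beta\ge\beta_c$, then $\xi(\beta)=\infty$ by Lemma \ref{l:33}\thetag{2}. Hence \thetag{2} follows from \eqref{:1e}.
\end{proof}

\section{Appendices}\label{s:7}

\subsection{Proof of Lemma \ref{l:32}}\label{s:71}

The plane rotator model on a finite graph has density proportional to $\exp\{\sum J_{xy}\cos(\theta_x-\theta_y)\}$, where $J_{xy}\ge0$. In this subsection, $E$ denotes its expectation and $\tau$ its two-point function. We use four published results.

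\smallskip\noindent
\thetag{a} (Ginibre \cite{Gi}.) For integer vectors $n$ and $n'$, we have $E[\cos\langle n,\theta\rangle]\ge0$, and the covariance of $\cos\langle n,\theta\rangle$ and $\cos\langle n',\theta\rangle$ is non-negative. In particular, $\tau$ is non-decreasing in each coupling.

\smallskip\noindent
\thetag{b} (Gaussian inequality \cite{Bri}.) $E[\prod_{j=1}^4\cos\theta_{x_j}]$ is at most the sum, over the three pairings of $\{1,2,3,4\}$, of the products of the two expectations $E[\cos\theta_{x_i}\cos\theta_{x_j}]$.

\smallskip\noindent
\thetag{c} (Lieb \cite{Li} and Rivasseau \cite{Ri}.) If a set $S$ of vertices separates $x$ from $z$, then $\tau(x,z)\le\sum_{y\in S}\tau_{\mathrm{in}}(x,y)\tau(y,z)$. Here $\tau_{\mathrm{in}}$ refers to the subsystem formed by $S$ and the vertices on the side of $x$.

\smallskip\noindent
\thetag{d} (Messager, Miracle-Sol\'e, and Pfister \cite{MMP}.) If the angles on a set $S$ are fixed, then the expectation of $\cos\theta_x$ is largest when all the fixed angles are zero.

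\smallskip
Replace each edge of $G$ by a path of $N$ edges with couplings $N\beta$, and integrate out the new angles. As $N\to\infty$, the resulting normalized edge weight converges uniformly to a multiple of $w$; see \cite{NW,AHPS}. It is therefore enough to prove Lemma \ref{l:32} for the rotator models on the subdivided graphs, with all the vertices in the statement taken from $G$.

Claims \thetag{1} and \thetag{3} and the lower bound in \thetag{2} follow from \thetag{a} and \thetag{c}. For the upper bound in \thetag{2}, let
\begin{align*}
T_0=E[\cos(\theta_x+\theta_y-\theta_{x'}-\theta_{y'})],\qquad
T_\pm=E[\cos(\theta_x-\theta_y\pm(\theta_{x'}-\theta_{y'}))].
\end{align*}
By rotation invariance, \thetag{b} reads
\begin{align*}
\frac{T_0+T_++T_-}8\le\frac{\tau(x,y)\tau(x',y')+\tau(x,x')\tau(y,y')+\tau(x,y')\tau(y,x')}4 .
\end{align*}
We have $T_0\ge0$ by \thetag{a}, and $(T_++T_-)/2=E[\cos(\theta_x-\theta_y)\cos(\theta_{x'}-\theta_{y'})]$. This gives \thetag{2}.

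For \thetag{4}, we rotate all the angles by $\pm\pi/2$ and use \thetag{d}. It then suffices to bound the expectation of $\cos\theta_0$ with zero angles on $\partial B_r$. Join a new vertex $*$ to each point of $\partial B_r$ with coupling $J$. The expectation in question is the limit of $\tau(0,*)$ as $J\to\infty$. Because $\partial B_r$ separates $0$ from $*$, \thetag{c} and \thetag{a} give $\tau(0,*)\le\sum_{y\in\partial B_r}\tau_{B_r}(0,y)$. This proves \thetag{4}.
\qed

\subsection{Proof of \eqref{:3f}}\label{s:72}

We show that $\G(z)=\pi^{-1}\log|z|+O(1)$ uniformly for $1\le|z|\le L/2$. We take $k\in(-\pi,\pi]^2$ in \eqref{:3b}. Let $\psi$ be a smooth function with values in $[0,1]$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Because $|e^{ik\cdot z}-1|^2\le C|z|^2\lambda(k)$, the part of \eqref{:3b} with the weight $\psi(|z|k)$ is bounded. With $f(k)=\{1-\psi(|z|k)\}/\lambda(k)$ and $f(0)=0$, the remaining part is
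\begin{align*}
\frac2{L^2}\sum_kf(k)-\frac2{L^2}\sum_kf(k)\cos(k\cdot z).
\end{align*}
Because $1/\lambda(k)=1/(k_1^2+k_2^2)+O(1)$, comparison with an integral shows that the first term is $\pi^{-1}\log|z|+O(1)$. For the second term, we sum by parts once in a direction $j$ with $|z_j|=|z|$. We have $|e^{2\pi iz_j/L}-1|\ge c|z|/L$ and $|\nabla f(k)|\le C(|k|+|z|^{-1})^{-3}$. The second term is therefore bounded by $C|z|^{-1}L^{-2}\sum_k(|k|+|z|^{-1})^{-3}\le C$.
\qed

\subsection{Proof of \eqref{:5f} and \eqref{:5g}}\label{s:73}

The measures $\pi_t$ have uniform Gaussian tails, and $\pi_{t'}(j)/\pi_t(j)\le Ce^{C|j|}$. This gives \eqref{:5f}. For $j\ge0$, the ratio $\pi_t(j+1)/\pi_t(j)$ is bounded, and it is at most $1/4$ for $j\ge C$. Hence, for $i,j\ge1$,
\begin{align*}
\sum_{l=1}^j\pi_t(l)^{-1/2}\le C\pi_t(j)^{-1/2},\qquad\sum_{l\ge i}\pi_t(l)^{1/2}\le C\pi_t(i)^{1/2}.
\end{align*}
By the Cauchy--Schwarz inequality,
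\begin{align*}
\sum_{j\ge1}\pi_t(j)\{f(j)-f(0)\}^2
&\le C\sum_{j\ge1}\pi_t(j)^{1/2}\sum_{i=1}^j\pi_t(i)^{1/2}\{f(i)-f(i-1)\}^2\\
&\le C\sum_{i\ge1}\pi_t(i)\{f(i)-f(i-1)\}^2 .
\end{align*}
We also have $\pi_t(i)\le C\min\{\pi_t(i-1),\pi_t(i)\}$ for $i\ge1$. The sum over $j\le-1$ is treated in the same way. Because $\Var_{\pi_t}(f)\le\sum_j\pi_t(j)\{f(j)-f(0)\}^2$, we obtain \eqref{:5g}.
\qed

\end{document}
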